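\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\begin{center}
{\bf \Large Simplicial Maps of Arc and Curve Complexes\\[3pt] Induced by Coverings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We characterize finite coverings of surfaces by their action on curves and on arcs. Let $S$ be a closed orientable surface of genus at least $4$. Assign to each nonseparating curve on $S$ a multicurve on an arbitrary compact orientable surface $S'$. Suppose that disjointness is preserved, and that each vertex of a Farey triangle is sent into the subsurface filled by the images of the other two. We prove that either no two images cross, or the assignment is given by taking preimages under a finite covering $S'\to S$. We also prove that an injective assignment of arc systems to arcs which preserves triangulations is induced by a finite covering, when the source has Euler characteristic at most $-4$. Neither theorem assumes a bound on the target or equivariance under a group.
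\end{abstract}

\section{Introduction}

All surfaces in this paper are compact and oriented. The letters $S,S',R,R'$ denote connected surfaces of negative Euler characteristic; $S$ is closed of genus $g$, and $R,R'$ have nonempty boundary. Curves and arcs are simple and essential, and are usually identified with their isotopy classes. We write $i(\cdot,\cdot)$ for geometric intersection number, $t_a$ for the Dehn twist about $a$, and $\Mod(\cdot)$ for the mapping class group, with the boundary fixed pointwise. A \emph{multicurve} is a possibly empty set of disjoint, nonisotopic curves. The subsurface \emph{filled} by a finite set of curves in minimal position is a regular neighborhood of their union together with its complementary discs. A \emph{Farey triangle} is a triple of curves $\{a,b,t_b(a)\}$ with $i(a,b)=1$.

A \emph{collineation} from $S$ to $S'$ is a function $f$ from the nonseparating curves on $S$ to the multicurves on $S'$ such that:
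\begin{itemize}
\item[(C1)] if $i(a,b)=0$, then $i(f(a),f(b))=0$;
\item[(C2)] if $\{a,b,c\}$ is a Farey triangle, listed in any order, then $f(c)$ is isotopic into the subsurface filled by $f(a)\cup f(b)$.
\end{itemize}
Condition (C1) says that $f$ is a simplicial map which may take several values. Condition (C2) is the analogue of sending collinear points to collinear points. We call $f$ \emph{degenerate} if $i(f(a),f(b))=0$ for all $a$ and $b$. A finite covering $\phi:S'\to S$ gives the nondegenerate collineation $a\mapsto\phi^{-1}(a)$.

Our main results are the following.

\begin{theorem}\label{curves}
Let $S$ be a closed surface of genus $g\geq4$, and let $S'$ be arbitrary. If $f$ is a nondegenerate collineation from $S$ to $S'$, then there is a finite covering $\phi:S'\to S$, unique up to homotopy, such that $f(a)=\phi^{-1}(a)$ for every nonseparating curve $a$.
\end{theorem}

\begin{theorem}\label{arcs}
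Suppose that $\chi(R)\leq-4$, and let $R'$ be arbitrary. Let $\lambda$ assign to each arc $a$ on $R$ a nonempty set $\lambda(a)$ of arcs on $R'$. Suppose that $\lambda(a)$ and $\lambda(b)$ have no common element when $a\neq b$, and that $\lambda(T)=\bigcup_{a\in T}\lambda(a)$ is a triangulation of $R'$ for every triangulation $T$ of $R$. Then there is a finite covering $\phi:R'\to R$ such that $\lambda(a)=\phi^{-1}(a)$ for every arc $a$.
\end{theorem}

Theorem \ref{curves} has consequences for ordinary simplicial maps and for homomorphisms.

\begin{cor}\label{single}
Let $g\geq4$. A simplicial map from the complex of nonseparating curves on $S$ to the curve complex of $S'$ which satisfies {\rm(C2)} either has image in one simplex or is induced by a homeomorphism.
\end{cor}

\begin{cor}\label{hom}
Let $g\geq4$, let $G\leq\Mod(S)$, and let $\rho:G\to\Mod(S')$ be a homomorphism. Suppose that for each nonseparating curve $a$, some nontrivial power of $t_a$ lies in $G$ and is sent to a multitwist, with support $f(a)$. If $f$ satisfies {\rm(C2)}, then either all these multitwists commute, or there is a finite covering $\phi:S'\to S$ with $\phi\circ\rho(h)\simeq h\circ\phi$ for all $h\in G$.
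\end{cor}

The rigidity of these complexes goes back to Ivanov \cite{Iv}, Korkmaz \cite{K} and Luo \cite{L}, who computed the automorphisms of the curve complex. Irmak \cite{Ir} did the same for nonseparating curves. Irmak and McCarthy \cite{IM} showed that injective simplicial self-maps of the arc complex come from homeomorphisms; for $\chi(R)\leq -4$ this is the case of Theorem \ref{arcs} in which $R'=R$ and each $\lambda(a)$ is one arc. Disarlo \cite{D} classified isomorphisms between arc complexes of marked surfaces. Shackleton \cite{Sh} and Hern\'andez Hern\'andez \cite{HH} classified embeddings and edge-preserving maps between curve complexes, when the complexity of the target is at most that of the source.

Less is known for larger targets; see the survey \cite{AS2}. Embeddings of pants graphs \cite{A} and of flip graphs \cite{AKP} come from subsurface inclusions, so coverings do not appear there. Rafi and Schleimer \cite{RS} proved that coverings give quasi-isometric embeddings of curve complexes, and Aramayona, Leininger and Souto \cite{ALS} used coverings to construct injections between mapping class groups. Aramayona and Souto \cite{AS1} and De Pool \cite{DP} classified homomorphisms between mapping class groups under upper bounds on the target genus. De Pool also classified, for all targets, the homomorphisms of the full group which send Dehn twists to multitwists. Those homomorphisms satisfy (C2), and they come from embeddings. The closest characterization of coverings that we know is analytic: Benirschke and Serv\'an \cite{BS} proved that holomorphic isometric embeddings of Teichm\"uller spaces of dimension at least two are covering constructions.

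We do not classify all simplicial embeddings, and we do not prove that (C2) holds for arbitrary homomorphisms. Condition (C2) cannot be omitted from Theorem \ref{curves}, as the puncturing embeddings of \cite{RS} show. The theorem fails for $g=2$ because of the hyperelliptic quotient, and we leave $g=3$ open. Theorem \ref{arcs} fails for the one-holed torus: send the arc of each slope to the two arcs of that slope which join distinct holes of a four-holed sphere.

Section 2 proves Theorem \ref{arcs}. It follows the plan of \cite{Iv,IM}, which is to recognize triangles, glue them, and propagate by flips. Sections 3 and 4 prove Theorem \ref{curves}. The main step is a count in Section 3 which produces a covering over each subsurface of genus two. Building curves from Farey triangles is an idea of Luo \cite{L}, and moving a finite configuration by twists about its own curves is used in \cite{AL}.

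\section{Triangulations}

In this section $R,R'$ and $\lambda$ are as in Theorem \ref{arcs}. We give the interiors of the surfaces complete hyperbolic metrics of finite area, so that arcs are geodesics and triangles are ideal. The arcs of $\lambda(a)$, and their lifts to $\mathbb H^2$, have \emph{color} $a$. A triangle of $\lambda(T)$ is also a triangle of $\lambda(T')$ whenever $T'$ contains the colors of its sides. It is \emph{monochrome} if its three sides have the same color.

An arc $a\in T$ is \emph{flippable} if it lies in two different triangles. Otherwise it is the \emph{inner arc} of a self-folded triangle, whose remaining side we call its \emph{loop}. An inner arc becomes flippable once its loop is flipped.

For flippable $a$, let $Q$ be the quadrilateral around $a$, with sides $p,q,r,s$ in cyclic order. Let $a^*$ be the other diagonal and $T^*$ the flipped triangulation. We choose the labels so that the triangles in $Q$ are $(a,p,q),(a,r,s)$ for $T$, and $(a^*,q,r),(a^*,s,p)$ for $T^*$. The lifts of $\lambda(T\setminus\{a\})$ cut $\mathbb H^2$ into convex ideal polygons, possibly with infinitely many sides, which we call \emph{cells}. Each cell has one triangulation by diagonals of color $a$ and another by diagonals of color $a^*$.

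\begin{prop}\label{sides}
Let $a\in T$ be flippable, and let $\tau$ be a triangle of $\lambda(T)$ with sides of colors $a$ and $b\neq a$. Then $b$ is a side of $Q$, or an inner arc whose loop is a side of $Q$.
\end{prop}

\begin{proof}
Let $\beta$ be a side of $\tau$ of color $b$. Lift $\tau$ to a triangle $xyv$ in a cell, with $xy$ over $\beta$. Let $xyv^*$ be the triangle on $xy$ in the other triangulation of the cell. Since $\tau$ has a side of color $a$, we have $v\neq v^*$. We may assume that the cyclic order is $x,v,v^*,y$. The edges $vy$ and $xv^*$ cross, so their colors are $a$ and $a^*$. Every geodesic which crosses $xy$ crosses at least one of these two edges.

Let $T'$ be any triangulation containing the sides of $Q$. Each arc of $T'$ other than $a$ and $a^*$ is disjoint from both of them, so no arc of its color crosses $\beta$. The arcs of color $a$ or $a^*$ do not cross $\beta$ either. Hence $\beta\in\lambda(T')$, and so $b\in T'$. If $b$ were not as stated, one or two flips would remove it from $T$ and keep the sides of $Q$.
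\end{proof}

We call $a$ \emph{regular} in $T$ if each triangle containing $a$ is adjacent to three distinct other triangles. Then $a$ is flippable, and $p,q,r,s$ are distinct and flippable.

\begin{prop}\label{colors}
If $a$ is regular in $T$, then a triangle of $\lambda(T)$ with a side of color $a$ is monochrome or has colors $(a,p,q)$ or $(a,r,s)$.
\end{prop}

\begin{proof}
Suppose that the triangle $\tau$ has colors $a$ and $b\neq a$. By Proposition \ref{sides} and symmetry, we may assume that $b$ is $p$ or an inner arc with loop $p$. Suppose that $q$ is not a color of $\tau$, and flip $q$. The triangle $\tau$ persists. By regularity, $a$ and $p$ are still flippable, and $p$ is not a side of the new quadrilateral around $a$. If $b\neq p$, then $b$ is still an inner arc with loop $p$. This contradicts Proposition \ref{sides}. So $q$ is a color of $\tau$. Repeating the argument with $q$ in place of $b$ shows that $p$ is a color of $\tau$.
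\end{proof}

\begin{prop}\label{mono}
If $a$ is nonseparating, there is no monochrome triangle of color $a$.
\end{prop}

\begin{proof}
We first choose a position for $a$. Cut $R$ along $a$ and further arcs to obtain one polygon, which is made of $2|\chi(R)|\geq8$ triangles. Cut off four consecutive sides, exactly one of which is a copy of $a$, and reglue the two pieces along $a$. Now $a$ is a diagonal of a polygon, with three triangles on one side and at least five on the other. This polygon contains a pentagon $v_1\cdots v_5$ with $a=v_1v_3$, together with a further triangle on each of its five sides. Fix a triangulation outside the pentagon containing these five triangles. However we triangulate the pentagon, its diagonals are regular. The disjoint arcs $x=v_2v_4$ and $x'=v_2v_5$ are each obtained by flipping $a$ in such a triangulation.

Suppose that there is a monochrome triangle of color $a$. Let $M\subset\mathbb H^2$ be a component of the union of the lifts of all such triangles. It is a convex ideal polygon. It does not project onto all of $R'$, so it has a side, and if it has infinitely many triangles it has infinitely many sides. In any case we can choose three sides of $M$. They cut off disjoint open intervals $I_1,I_2,I_3$ of the circle at infinity.

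Consider the triangulation in which $a^*=x$, and the cell $P$ containing $M$. By Proposition \ref{colors}, the triangle behind the $j$th chosen side has a vertex $z_j\in I_j$ at which the sides of $P$ have colors $\{p,q\}$ or $\{r,s\}$. In the other triangulation of $P$, each triangle which is not monochrome cuts off a single vertex, at which the colors are $\{q,r\}$ or $\{s,p\}$. That vertex is none of the $z_j$. Therefore the ideal triangle $z_1z_2z_3$ is covered by monochrome triangles of color $x$.

In the same way, some ideal triangle $z_1'z_2'z_3'$ with $z_j'\in I_j$ is covered by monochrome triangles of color $x'$. No geodesic separates these two ideal triangles, because some $I_j$ contains neither endpoint of the geodesic. So their interiors meet. This is impossible, since $x$ and $x'$ are distinct arcs of one triangulation.
\end{proof}

\begin{prop}\label{girth}
The surface $R$ has a triangulation whose dual graph has no separating edge and no cycle of length less than four.
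\end{prop}

\begin{proof}
We look for such a trivalent ribbon graph of genus $h$ with $n$ boundary components. The cube gives $(h,n)=(0,6)$, and the graph $K_{3,3}$ drawn on a torus with three hexagonal faces gives $(1,3)$. Joining the midpoints of two edges without a common vertex preserves both required properties. Every boundary walk contains a cycle of length at least four. So we may attach the new edge within one boundary component, or between any two different ones. These operations give $(h,n+1)$ and $(h+1,n-1)$, and they reach every surface with $\chi\leq-4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arcs}]
Take $T$ from Proposition \ref{girth}. Every $a\in T$ is nonseparating and regular, and $a^*$ is regular in $T^*$. By Propositions \ref{colors} and \ref{mono}, each triangle of $\lambda(T)$ has the three colors of a triangle of $T$. So each arc of color $a$ is the diagonal of a quadrilateral cell. Proposition \ref{colors}, applied to both diagonals, shows that the sides of this cell have colors $p,q,r,s$ in cyclic order. Hence the color-preserving maps of triangles fit together to a covering $\phi:R'\to R$, with $\lambda(a)=\phi^{-1}(a)$ for $a\in T$.

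Suppose that $\lambda=\phi^{-1}$ on some triangulation, and flip an arc $a$ of it. The interior of $Q$ lifts to disjoint open quadrilaterals, and $\lambda(a^*)$ consists of one diagonal from each. None of these diagonals is in $\lambda(a)$, so $\lambda(a^*)=\phi^{-1}(a^*)$. Any two triangulations of $R$ are joined by finitely many flips \cite{Ha,Mo}, and the theorem follows.
\end{proof}

\section{Subsurfaces of Genus Two}

From now on $g\geq4$ and $f$ is a nondegenerate collineation. We give $S'$ a hyperbolic metric with geodesic boundary, and represent multicurves by geodesics.

A \emph{chain} is a sequence of curves in which consecutive terms meet once and other pairs are disjoint. Let $\Sigma$ have genus $h\geq2$ and at most one boundary component. A \emph{Humphries system} on $\Sigma$ is a chain $c_1,\dots,c_{2h}$ together with one boundary curve of a regular neighborhood of $c_1\cup c_2\cup c_3$. The twists about these curves generate $\Mod(\Sigma)$; see \cite{Hu} and \cite[Section 4.4]{FM}.

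We call a set of nonseparating curves \emph{closed} if it contains the third vertex of every Farey triangle of which it contains two vertices. By (C2), for each simple closed curve $\gamma$ on $S'$ the set
\[
N(\gamma)=\{a: i(\gamma,f(a))=0\}
\]
is closed.

\begin{prop}\label{closed}
{\rm(i)} Let $A$ be a set of nonseparating curves, any two of which meet at most once. A closed set containing $A$ contains the orbit of $A$ under the group generated by the twists $t_a$, $a\in A$.

{\rm(ii)} Let $\Sigma$ have genus $h\geq2$ and one boundary component. If a curve $e$ meets an arc $\ell$ exactly once, then $e$ belongs to a Humphries system whose other curves miss $\ell$.
\end{prop}

\begin{proof}
For (i), if the closed set contains $w(A)$ for a mapping class $w$, then it contains $wt_a^{\pm1}(A)=t_{w(a)}^{\pm1}w(A)$ for $a\in A$. Now induct on word length. For (ii), all such pairs $(\ell,e)$ are homeomorphic. So we may take $\Sigma$ to be a regular neighborhood of the chain, $e=c_{2h}$, and $\ell$ an arc across the band which contains $c_{2h}$.
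\end{proof}

Call a curve on $S'$ \emph{isolated} if it crosses no $f(a)$. Deleting the isolated curves from every $f(a)$ leaves a nondegenerate collineation. If that collineation comes from a covering of $S$ by $S'$, then its values fill $S'$ and nothing was deleted. So we may assume that no component of any $f(a)$ is isolated.

\begin{prop}\label{cross}
If $i(a,b)=1$, then every component of $f(a)$ crosses $f(b)$.
\end{prop}

\begin{proof}
Choose a Humphries system on $S$ with $c_1=a$ and $c_2=b$. If $\gamma\in f(a)$ does not cross $f(b)$, then $N(\gamma)$ contains this system, by (C1). By Proposition \ref{closed}(i), $\gamma$ is isolated.
\end{proof}

We now fix a configuration in genus two. Let $\Gamma$ be the complete bipartite graph on $u_1,u_2,u_3$ and $v_1,v_2,v_3$. Give it the cyclic order $(u_1,u_2,u_3)$ at each $v_j$, the order $(v_1,v_2,v_3)$ at $u_2$ and $u_3$, and the opposite order at $u_1$. Let $e_{jk}$ be the cycle of length four which omits $u_j$ and $v_k$. Two of these cycles meet in a path. In the thickening of $\Gamma$ they cross once if the triples (common edge, edge of the first, edge of the second) have the same cyclic orientation at both ends of the path. Otherwise they can be made disjoint. This rule shows that
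\[
e_{21},\ e_{31},\ e_{22},\ e_{32},\ e_{23}
\]
is a chain, and that $\{e_{11},e_{21},e_{31}\}$ is a Farey triangle. The thickening has Euler characteristic $-3$ and contains a chain of four curves, so it has genus two and one boundary component. The complement of the first three curves has a pair of pants as its core, so the displayed chain is a Humphries system.

Let $Y\subset S$ be any subsurface of genus two with one boundary component, identified in any way with this thickening. Let $T$ be the dual triangulation of $Y$. It has nine arcs and six triangles, and no two of its arcs separate $Y$. Let $Z$ be the closure of $S\setminus Y$. Since $g\geq4$, we may regard $Z$ as a mirror copy of $Y$ with $g-4$ handles added inside one triangle. Doubling the arcs $\ell\in T$ gives nine disjoint curves $b_\ell$, each meeting $Z$ in one nonseparating arc.

Let $W\subset S'$ be the smallest $\pi_1$-injective subsurface containing $f(a)$ for all nonseparating $a\subset Y$. It need not be connected. Any two nonseparating curves, in $Y$ or in $S$, are joined by a sequence of curves in which consecutive terms meet once. So by Proposition \ref{cross}, $W$ is nonempty, none of its components is an annulus, and each component contains a curve of $f(a)$ for every nonseparating $a\subset Y$. We realize the components with geodesic boundary.

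For nonseparating $z\subset Z$, the multicurve $f(z)$ misses the interior of $W$, by (C1) and Proposition \ref{cross}. Some such $z$ meets $b_\ell$ once, so no component of $f(b_\ell)$ lies in $W$. Thus $f(b_\ell)\cap W$ consists of essential arcs. Let $X_\ell$ be the set of their isotopy classes; we say that they have \emph{color} $\ell$. The arcs of all nine colors are mutually disjoint. Some curve in $Y$ also meets $b_\ell$ once, so every color occurs in every component of $W$.

For a system $X$ of disjoint arcs in $W$, the components of its complement are its \emph{faces}. Let $K(X)$ be the set of noncontractible simple closed curves in $W$, boundary-parallel ones included, which have intersection number zero with $X$.

\begin{prop}\label{test}
Let $e\subset Y$ be a curve meeting $\ell\in T$ once. Let $\delta$ be an essential arc in $W$ which misses $f(a)$ for all nonseparating $a\subset Y$ disjoint from $\ell$. Then $\delta$ crosses $f(e)$. In particular, this holds for every $\delta\in X_\ell$.
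\end{prop}

\begin{proof}
By (C2), the set of nonseparating $a\subset Y$ with $i(\delta,f(a))=0$ is closed. If it contained $e$, it would contain all nonseparating curves in $Y$, by Proposition \ref{closed}. But their images fill $W$. The arcs of $X_\ell$ satisfy the hypothesis by (C1).
\end{proof}

It follows that different colors have no arc in common, since for $\ell\neq\ell'$ some cycle $e_{jk}$ meets $\ell$ and misses $\ell'$.

\begin{prop}\label{span}
If $\ell_1,\ell_2,\ell_3$ are the sides of a triangle of $T$, then
\[
K(X_{\ell_1})\cap K(X_{\ell_2})\subset K(X_{\ell_3}).
\]
\end{prop}

\begin{proof}
Let $\gamma$ belong to the left side. The closed set $N(\gamma)$ contains $b_{\ell_1}$, $b_{\ell_2}$ and all nonseparating curves in $Z$.

Suppose that $N(\gamma)$ contains a curve $\ell\cup\beta$, where $\ell$ is an arc in $Y$ and $\beta$ is a nonseparating arc in $Z$. By Proposition \ref{closed}(ii), $Z$ has a Humphries system whose curves meet $\beta$ at most once. By Proposition \ref{closed}(i), $N(\gamma)$ contains the $\Mod(Z)$-orbit of $\ell\cup\beta$. That is, it contains $\ell\cup\beta'$ for every nonseparating arc $\beta'$ in $Z$ with the same endpoints.

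Let $x_1\in\ell_1$ and $x_2\in\ell_2$ be the endpoints of the segment of $\partial Y$ at the corner of the triangle between $\ell_1$ and $\ell_2$. Let $y_1,y_2$ be the other endpoints of these arcs. Since $Z$ has genus at least two, it contains disjoint arcs from $x_2$ to $y_1$ and from $x_1$ to $y_2$ whose union does not separate $Z$. Interchange their ends at $x_1$ and $x_2$ along the segment, creating one crossing. This gives nonseparating arcs $\beta_j$ from $x_j$ to $y_j$. The curves $\ell_1\cup\beta_1$ and $\ell_2\cup\beta_2$ lie in $N(\gamma)$ and meet once, so both smoothings of their union lie in $N(\gamma)$.

One smoothing joins $x_1$ to $x_2$ by a short arc, and $y_1$ to $y_2$ by an arc homologous to $\beta_1+\beta_2\neq0$ in $H_1(Z,\partial Z;\mathbb Z/2)$. Push the short arc into $Y$. The resulting curve is isotopic to the union of $\ell_3$ and a nonseparating arc in $Z$. By the previous paragraphs, $b_{\ell_3}\in N(\gamma)$.
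\end{proof}

For each $\ell$, choose a minimal subset $B_\ell\subset X_\ell$ with $K(B_\ell)=K(X_\ell)$. It has an arc in every component of $W$.

\begin{prop}\label{indep}
For distinct $\ell_1,\ell_2\in T$, no face of $B_{\ell_1}\cup B_{\ell_2}$ is a disc.
\end{prop}

\begin{proof}
First suppose that some $B_\ell$ has a disc face $D$. If a side of $D$ borders a different face, then deleting that side does not change $K(B_\ell)$, contrary to minimality. Otherwise $B_\ell$ cuts a whole component of $W$ into the disc $D$. This is impossible, since that component contains a curve of $f(a)$ with $a$ disjoint from $\ell$.

Next we find disjoint curves $e_1,e_2\subset Y$ such that $e_j$ meets $\ell_j$ once and misses the other arc. If the endpoints of $\ell_1$ and $\ell_2$ are linked, cutting along the two arcs leaves a one-holed torus. If not, it leaves a pair of pants in which one boundary component contains a side of each arc, and the other two contain one side each. In both cases the two pairs of sides can be joined by disjoint arcs, and these give $e_1$ and $e_2$.

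Suppose now that $D$ is a disc face of $B_{\ell_1}\cup B_{\ell_2}$. By the first paragraph it has sides of both colors. Give the interior of $W$ a complete hyperbolic metric of finite area and make all arcs and curves geodesic, so that $D$ is an ideal polygon. The multicurve $f(e_j)$ meets $D$ in chords joining distinct sides of color $\ell_j$. By Proposition \ref{test}, it meets every such side. By (C1), no two of the chords cross.

Partition the sides of $D$ into the classes generated by being joined by a chord. Each class has one color and at least two elements, there are at least two classes, and no two classes interleave. Hence some class consists of consecutive sides; say its color is $\ell_1$. Let $\delta$ be the diagonal of $D$ which cuts off this class. It is an essential arc in $W$, and it misses $f(e_1)$. A closed geodesic which crosses $\delta$ must cross a side in the class. So $\delta$ misses $f(a)$ whenever $a\subset Y$ misses $\ell_1$. This contradicts Proposition \ref{test}.
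\end{proof}

\begin{prop}\label{local}
There is a finite covering $\phi:W\to Y$ such that $f(e)=\phi^{-1}(e)$ for each of the nine curves $e=e_{jk}$.
\end{prop}

\begin{proof}
If adding an arc to a system $X$ does not change $K(X)$, then the number of disc faces increases by one. Indeed, the arc must cut a disc off its face, since otherwise it would essentially cross a boundary-parallel curve of that face.

Let $\ell_1,\ell_2,\ell_3$ bound a triangle $\Delta$ of $T$. By Propositions \ref{span} and \ref{indep}, the system $B_{\ell_1}\cup B_{\ell_2}\cup B_{\ell_3}$ has exactly $|B_{\ell_3}|$ disc faces. By symmetry, and since $\Gamma$ is connected, all the sets $B_\ell$ have the same cardinality $d$. We say that these $d$ discs lie \emph{over} $\Delta$. By Proposition \ref{indep}, each has sides of all three colors.

Let $\ell\in T$ not be a side of $\Delta$. Some cycle $e=e_{jk}$ meets $\ell$ and misses $\Delta$. Then $f(e)$ crosses every arc of $B_\ell$, and it misses the discs over $\Delta$. So no arc of $B_\ell$ lies in these discs, and they are faces of the whole system $B=\bigcup_{\ell\in T}B_\ell$.

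We have found $6d$ distinct faces of $B$, each with at least three sides. The $9d$ arcs of $B$ have only $18d$ sides in all. Therefore these faces are triangles, and there are no others. An arc of $B$ cannot have triangles over the same $\Delta$ on both sides, for then the other two colors of $\Delta$ would have a disc face. So the dual graph of $B$ is a $d$-fold covering of $\Gamma$.

Let $e=e_{jk}$. The multicurve $f(e)$ misses all arcs whose colors do not occur on $e$, so each of its components follows a lift of the cycle $e$. It crosses every arc whose color does occur on $e$, so it consists of all the lifts.

It remains to check that the triangles are glued as they are in $Y$. Let $\alpha\in B_\ell$. The quadrilateral around $\alpha$ has the same four colors as the quadrilateral around $\ell$. Pair the two outer sides of one triangle at $\ell$ with the two outer sides of the other. Both pairings are realized by two cycles of length four in $\Gamma$ which share only the edge dual to $\ell$. For one pairing the cycles $e,e'$ are disjoint in $Y$. Their lifts through $\alpha$ belong to $f(e)$ and $f(e')$, so they do not cross. Hence the four colors have the same cyclic order around $\alpha$ as around $\ell$, up to reversal. The color-preserving maps of triangles now fit together to give $\phi$.
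\end{proof}

\section{Coverings}

In this section we assemble the coverings of Proposition \ref{local}. A \emph{partial covering} is a finite covering $\phi:W\to\Sigma$, where $\Sigma$ is a subsurface of $S$ and $W$ is a subsurface of $S'$, possibly disconnected. Let $o_\phi$ be $1$ on the components of $W$ where $\phi$ preserves orientation, and $-1$ on the others. We say that $\phi$ is \emph{correct} on a nonseparating curve $a\subset\Sigma$ if $\phi^{-1}(a)$ is isotopic to $f(a)$ in $S'$.

A \emph{short chain} is a chain $a,b,a'$ such that $a\cup a'$ does not separate $S$. Up to homeomorphism, $S$ has one short chain and one Farey triangle, and both occur among the curves $e_{jk}$. So by Proposition \ref{local}, for each short chain and for each Farey triangle some partial covering is correct on its three curves.

Suppose that $\phi$ is correct on curves $a,b$ which meet once. In each component of $W$, all crossings of $\phi^{-1}(a)$ with $\phi^{-1}(b)$ have the same sign. So these multicurves are in minimal position, and one isotopy carries them to the geodesic multicurves $f(a)$ and $f(b)$ \cite[Lemma 2.9]{FM}. Since $t_b^{\pm1}(a)$ are the two smoothings of $a\cup b$, we obtain:
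\begin{itemize}
\item[$(*)$] $\phi^{-1}(t_b^{\pm1}(a))$ is the result of smoothing every crossing of $f(a)\cup f(b)$, in the direction given by the sign $\pm o_\phi$ at that crossing.
\end{itemize}

\begin{prop}\label{signs}
For each pair $a,b$ with $i(a,b)=1$, there is a function $\epsilon(a,b)$ from the set $f(b)$ to $\{1,-1\}$ with the following properties.
\begin{itemize}
\item[\rm(i)] A partial covering $\phi$ which is correct on $a$ and $b$ is correct on $t_b(a)$ if and only if $o_\phi=\epsilon(a,b)$ on $f(b)$.
\item[\rm(ii)] If $a,b,a'$ is a short chain, then $\epsilon(a,b)=\epsilon(a',b)$.
\item[\rm(iii)] $\epsilon(t_b(a),b)=\epsilon(a,b)$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $\psi$ correct on $a$, $b$ and $t_b(a)$, and let $\epsilon(a,b)$ be the restriction of $o_\psi$.

(i) If $o_\phi=o_\psi$ on $f(b)$, then $\phi$ is correct on $t_b(a)$ by $(*)$. Otherwise the signs differ on some component of $f(a)\cup f(b)$. By $(*)$, $f(t_b(a))$ then contains a component of $\phi^{-1}(t_b^{-1}(a))$. This component has nonzero algebraic intersection number with $\phi^{-1}(t_b(a))$, so $\phi$ is not correct on $t_b(a)$.

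(ii) Choose $\phi$ correct on $a,b,a'$. Suppose that the two functions differ at $\gamma\in f(b)$. By $(*)$, there is a sign $\eta$ such that $f(t_b(a))$ contains all components of $\phi^{-1}(t_b^{\eta}(a))$ which meet $\gamma$, and $f(t_b(a'))$ contains all components of $\phi^{-1}(t_b^{-\eta}(a'))$ which meet $\gamma$. The curves $t_b^{\eta}(a)$ and $t_b^{-\eta}(a')$ cross twice, with the same sign, in an annulus about $b$. So their lifts cross near $\gamma$, and these crossings cannot be removed. This contradicts (C1), since $t_b(a)$ and $t_b(a')$ are disjoint.

(iii) Consider a disc containing the points
\[
p_1=(0,0),\quad p_2=(2,0),\quad p_3=(1,1),\quad p_4=(3,0),\quad p_5=(-1,0).
\]
Its double cover branched at these points has genus two and embeds in $S$. Let $b$ be the preimage of the segment $p_1p_2$, and let $a_0,a_1,a_2,a_3$ be the preimages of $p_1p_3$, $p_2p_4$, $p_1p_5$, $p_2p_3$. Each triple $a_j,b,a_{j+1}$ is a short chain, and $a_3=t_b^{\pm1}(a_0)$. So (iii) follows from (ii) and a change of coordinates.
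\end{proof}

\begin{prop}\label{spread}
Let $\Sigma\subset S$ have genus at least two and one boundary component, and let $\phi:W\to\Sigma$ be a partial covering. Suppose that $\phi$ is correct on a Humphries system $A$ of $\Sigma$, and on a Farey triangle with two vertices in $A$. Then $\phi$ is correct on every nonseparating curve in $\Sigma$.
\end{prop}

\begin{proof}
Suppose that $\phi$ is correct on $a$, $b$ and $t_b(a)$. Choose $\psi$ correct on $t_b^{-1}(a)$, $b$ and $a$. Parts (i) and (iii) of Proposition \ref{signs} give $o_\psi=o_\phi$ on $f(b)$, so $\phi$ is correct on $t_b^{-1}(a)$ by $(*)$. Thus correctness passes from a Farey triangle to each adjacent one, and hence to every curve in the one-holed torus which contains it. Call such a torus correct.

By parts (i) and (ii), if $\phi$ is correct on a short chain $a,b,a'$ and the torus of $a,b$ is correct, then so is the torus of $b,a'$. The crossing graph of $A$ is a tree, and any two adjacent edges of it form a short chain. So the tori of all crossing pairs in $A$ are correct. For $b\in A$, it follows that $t_b^{\pm1}(A)$ again satisfies the hypotheses. By induction $\phi$ is correct on $w(A)$ for every $w\in\Mod(\Sigma)$.
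\end{proof}

In particular, the covering of Proposition \ref{local} is correct on every nonseparating curve in $Y$. We call a partial covering $W\to Y$ a \emph{chart} if $Y$ has genus two and one boundary component, $W$ is $\pi_1$-injective in $S'$, and the covering is correct on all nonseparating curves in $Y$. Every such $Y$ has a chart.

\begin{prop}\label{overlap}
Let $\phi$ and $\psi$ be charts whose base surfaces both contain a short chain $a,b,a'$ of oriented curves. Then $o_\phi=o_\psi$ on $f(a)\cup f(b)\cup f(a')$, and the two charts induce the same orientations on these curves.
\end{prop}

\begin{proof}
Let $V$ be a regular neighborhood of the chain. It is a two-holed torus with nonseparating boundary curves $m,m'$. After isotopy, both charts restrict to coverings of $V$ by a regular neighborhood $V'$ of $f(a)\cup f(b)\cup f(a')$. Their signs agree, since both equal $\epsilon(a,b)$ on $f(b)$.

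At a crossing, the sign and the orientation of one curve determine the orientation of the other. So on each component of $V'$, the induced orientations all agree or all disagree. In the second case $\psi$ is isotopic on this component to $\iota\circ\phi$, where $\iota$ is the hyperelliptic involution of $V$. Since $\iota$ interchanges $m$ and $m'$, a boundary curve of the component then belongs to both $f(m)$ and $f(m')$. But $m$ and $m'$ are nonisotopic and not boundary-parallel in the base of $\phi$. As the total space of $\phi$ is $\pi_1$-injective, no lift of $m$ is isotopic in $S'$ to a lift of $m'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Let $c_1,\dots,c_{2g}$ be a chain of oriented curves on $S$, and put $\Theta=\bigcup c_j$ and $\Theta'=\bigcup f(c_j)$. A regular neighborhood $\Sigma$ of $\Theta$ is the complement of an open disc in $S$. Choose a chart over a regular neighborhood of each four consecutive curves.

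By Proposition \ref{overlap}, the charts orient the curves of $\Theta'$ consistently, and their signs define a locally constant function on $\Theta'$. They also show that for $1<j<2g$ the crossings with $f(c_{j-1})$ and $f(c_{j+1})$ alternate along each component of $f(c_j)$. We obtain a covering of graphs $\Theta'\to\Theta$ which respects the orientations of the curves. On each component of $\Theta'$, it preserves the cyclic order at all vertices or reverses it at all vertices. So it extends to a partial covering $\phi:W\to\Sigma$, where $W$ is a regular neighborhood of $\Theta'$.

Up to isotopy, $\phi$ restricts to each of the charts. It is therefore correct on the chain, on the boundary curves of a neighborhood of $c_1\cup c_2\cup c_3$, and on $t_{c_2}(c_1)$. By Proposition \ref{spread}, it is correct on every nonseparating curve in $\Sigma$.

We now extend $\phi$ over the missing disc. Choose nonseparating curves $a,a'\subset\Sigma$ which bound a pair of pants $P$ together with $\partial\Sigma$. They are isotopic in $S$, so $\phi^{-1}(a)$ and $\phi^{-1}(a')$ are isotopic in $S'$. Let $P'$ be a component of $\phi^{-1}(P)$, of degree $k$, and let $\gamma$ be a boundary curve of $P'$ over $a$. Then $\gamma$ and some lift $\gamma'$ of $a'$ bound an annulus $U\subset S'$.

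Every component of $\phi^{-1}(\Sigma\setminus P)$ has positive genus, so none lies in $U$. Hence $P'\subset U$, and the interior of $U$ contains no lift of $a$ or $a'$. Thus $P'$ is planar, and $\gamma,\gamma'$ are its only boundary curves over $a\cup a'$. Since $\chi(P')=-k$, it has $k$ boundary curves over $\partial\Sigma$. Each of these has degree one and bounds a disc in $U$ whose interior misses $W$.

So every boundary curve of $W$ has degree one and bounds a complementary disc. Adding these discs to $W$ gives a closed surface, which is all of $S'$ because $S'$ is connected. The map $\phi$ extends to a covering $S'\to S$. Every curve on $S$ is isotopic into $\Sigma$, so this covering induces $f$.

Finally, any covering $S'\to S$ which induces $f$ restricts to a chart over each of the subsurfaces used above. By Proposition \ref{overlap}, it agrees with $\phi$ on $\Theta'$ after an isotopy. The complement of $\Theta'$ consists of discs and $S$ is aspherical, so the two coverings are homotopic.
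\end{proof}

\begin{proof}[Proof of Corollary \ref{single}]
If the image is not in one simplex, Theorem \ref{curves} gives a covering in which every nonseparating curve has connected preimage. Let $a$ and $b$ meet once, and regard them as loops based at their crossing. The loop $b$ permutes the fiber transitively, so some $ab^n$ fixes a point of the fiber. Since $ab^n$ represents a nonseparating simple curve, it also acts transitively. Hence the covering has degree one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hom}]
The support $f(a)$ does not depend on the chosen power of $t_a$. Two multitwists commute exactly when their supports do not cross, so $f$ satisfies (C1). If $f$ is nondegenerate, Theorem \ref{curves} gives a covering $\phi$ which induces it. For $h\in G$ we have $f(h(a))=\rho(h)(f(a))$. So the covering $h^{-1}\circ\phi\circ\rho(h)$ also induces $f$, and by uniqueness it is homotopic to $\phi$.
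\end{proof}

\end{document}
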